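\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tail}{Tail}

\title{Sample-Optimal Super-resolution and Sparse Continuous Fourier Transform in Every Dimension, in Almost Linear Time}
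\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Super-resolution asks for the positions and strengths of $k$ separated point sources, given noisy Fourier measurements from a bounded window. Jin, Liu and Song solved this problem in dimension $d$ under arbitrary square-integrable noise. Their sample complexity and running time carry a factor of at least $2^{\Theta(d\log d)}\log^d k$, and their approximation ratio grows with $d$.

We determine the sample complexity in every dimension. Let $F$ be the bandwidth, $T$ the duration, $\delta$ the relative precision, and $N=(\sqrt d\,FT)^d$. Our algorithm takes $O(k\log(N/k)+kd\log(1/\delta))$ samples, and its approximation ratio is an absolute constant. For any fixed $\gamma>0$ it runs in time $k^{1+\gamma}\poly(\log N,\log(1/\delta))$, provided that the duration exceeds the inverse separation by a factor $d\cdot\mathrm{polylog}(k/\delta)$. A matching lower bound of $\Omega(k\log(N/k))$ holds at every small constant precision, even for adaptive algorithms.
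\end{abstract}

\section{Introduction}

An imaging system sees an object through a bounded part of its Fourier transform. If the object consists of a few point sources, their positions can still be found far more accurately than diffraction suggests. Measurements are usually the expensive resource, so one would like to know how many are needed, and whether that many can be processed quickly.

We use the model of Jin, Liu and Song \cite{jls}, which extends that of Price and Song \cite{ps}. Write $e_f(t)=e^{2\pi\ii f^\top t}$ and call $ve_f$ a \emph{tone}. The signal is $x=x^*+g$ with $x^*=\sum_{j=1}^kv_je_{f_j}$. The frequencies lie in $[-F,F]^d$, at pairwise $\ell_2$-distance at least $\eta$. We assume $\eta\le2\sqrt dF$, which is automatic for $k\ge2$. An algorithm may sample $x$ anywhere in a cube of side $T$, and $\|h\|_T^2$ is the mean of $|h|^2$ over this cube. The noise $g$ is arbitrary. For $0<\delta\le1/2$, put
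\[
\N^2=\|g\|_T^2+\delta\sum_j|v_j|^2,\qquad N=(\sqrt d\,FT)^d,\qquad \ell=\lceil\log_2(4k/\delta)\rceil .
\]
Up to a factor $2^{O(d)}$, $N$ is the number of distinguishable frequencies. For an output $x'=\sum_{j=1}^kv_j'e_{f_j'}$, suitably indexed, the \emph{tone error} is $\sum_j\|v_j'e_{f_j'}-v_je_{f_j}\|_T^2$ and the \emph{signal error} is $\|x'-x\|_T^2$.

The main theorem of \cite{jls} gives tone error $O(d^5)\N^2$ once $\eta T\gtrsim d^{4.5}\log d\cdot\log(kd/\delta)$, at the costs in Table~\ref{tab}. Its counterpart for the signal error also needs $\eta T\gtrsim d^{1.5}k^{1-1/d}\log(kd/\delta)$.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
{\bf Refs} & {\bf \# Samples} & {\bf Running time} & {\bf Error}\\ \hline
\cite{ps}, $d=1$ & $k\,\ell^{O(1)}\log N$ & $k$ & $O(\N^2)$\\ \hline
\cite{jls} & $2^{O(d\log d)}k\,\ell^{d+1}\log\frac F\eta\log\log\frac F\eta$ & $2^{O(d\log d)}k\,\ell^{O(d)}$ & $O(d^5\N^2)$\\ \hline
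Theorem~\ref{thm:intro} & $k\log(N/k)+kd\log(1/\delta)$ & $k^{1+\gamma}$ & $O(\N^2)$\\ \hline
Theorem~\ref{thm:introlb} & $\Omega(k\log(N/k))$ & any & $O(\N^2)$\\ \hline
\end{tabular}
\caption{Results under arbitrary square-integrable noise. Times omit factors $\poly(\ell,\log N)$.}\label{tab}
\end{table}

Jin, Liu and Song ask for an error bound independent of $d$, and for a sample complexity that is not exponential in $d$. We address the sharp form of these questions:
\begin{center}
\emph{What is the optimal number of samples in dimension $d$, and can a fast algorithm attain it?}
\end{center}

\subsection{Our results}

Below, $C$ denotes an absolute constant. In all our statements $d\le\log N$.

\begin{theorem}[Tone and signal estimation, see Theorem~\ref{thm:main}]\label{thm:intro}
Fix $0<\gamma\le1$ and let $T\ge d\,\ell^{C/\gamma}/\eta$. There is an algorithm whose tone error and signal error are both at most $C\N^2$ with probability at least $9/10$. It takes
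\[
O\big(\gamma^{-1}k\log(N/k)+kd\log(1/\delta)\big)
\]
samples and $k^{1+\gamma}\poly(\ell,\log N)$ time. It does not need to know $\N$.
\end{theorem}

\begin{theorem}[Informal lower bound, see Theorem~\ref{thm:lb}]\label{thm:introlb}
Suppose that $\eta T\ge C$ and that $k$ balls of radius $\eta$ have at most half the volume of $[-F,F]^d$. If $\delta$ is below a small constant, then tone error $O(\N^2)$ requires $\Omega(k\log(N/k))$ samples, even for adaptive algorithms.
\end{theorem}

Under these hypotheses the sample complexity is therefore $\Theta(k\log(N/k))$, uniformly in $d$, $k$, $F$ and $T$. This holds for every small constant $\delta$, and down to $\delta=(k/N)^{O(1/d)}$.

\begin{remark}[Other durations]
Theorem~\ref{thm:main} trades duration against time, while keeping error $O(\N^2)$ and $O(k\log N+kd\log(1/\delta))$ samples. At one end, $T\ge Cd^3/\eta$ gives time $k\,\ell^{O(d)}\poly(\log N)$. This duration is independent of $k$ and $\delta$, even for signal estimation. At the other end, $T\gtrsim d\,\ell\,k^{1/r}/\eta$ for a constant $r$ gives time $k\poly(\ell,\log N)$ in every dimension.
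\end{remark}

\paragraph{Preliminary discussion.}
We do not remove the term $kd\log(1/\delta)$, so we do not claim optimality for very small $\delta$. Our running time also has a higher power of $\log N$ than that of \cite{jls}. Their algorithm is non-adaptive and fails with probability $1/\poly(k)$, whereas ours chooses its batch sizes adaptively. Remark~\ref{rem:var} obtains these two properties at the cost of factors $O(\log\log(4/\delta))$ and $O(\log k)$, respectively.

\subsection{Related works}

\paragraph{The continuous model.}
Huang and Kakade \cite{hk} use about $k^2$ samples and ask whether a number linear in $k$ is possible in polynomial time. Chen \cite{chen} treats noiseless signals, with cost and duration polynomial in $k$ and $d$. Kalavasis, Kothari, Li and Zampetakis \cite{kklz} project onto lines and obtain cost nearly linear in $kd$. Their error bound depends on the largest value of $|g|$ at a sampled point, which for $m$ samples can be of order $\sqrt m\,\|g\|_T$. Their frequency error also loses a power of $d$.

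\paragraph{The discrete model.}
Here $N$ is the length of the signal. The bound $O(k\log N)$ is known in constant dimension with time $\widetilde O(N)$ \cite{ik}, and in dimension one with sublinear time \cite{kap}. In arbitrary dimension, $O(k\log k\log N)$ samples suffice with time $\widetilde O(N)$ \cite{nsw}. Cheraghchi and Lyu \cite{cl} recently reduced the time to $\widetilde O(k^{7/2})$ when the side is a power of two. Hassanieh, Indyk, Katabi and Price \cite{hikp} proved an adaptive lower bound of $\Omega(k\log(N/k)/\log\log N)$.

\subsection{Our techniques}

\paragraph{The obstacles.}
One hashing in \cite{jls} reads the whole support of a sharp $d$-dimensional filter, which is exponentially larger than $k$. The optimal budget allows only $O(k)$ samples for each bit of the frequencies, with no logarithmic factor to spare.

\paragraph{Our approach.}
We average over a random progression whose rank $r$ may be far below $d$. This filter is a probability measure, so $B$ random points from it estimate every bin with variance $O(1/B)$ times the energy. The exponential loss is now in $r$, and it affects only the time.

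Such a filter has little dynamic range, so we work in rounds with geometrically decreasing thresholds $\tau$. A round first refines the known tones, with $O(kd)$ samples. It then searches for missing tones above $\tau$, with $O(\log N)$ blocks of size about $M/\tau^2$, where $M$ is the missing energy. A tone contributes a geometric series to these sizes until it is found, so the sizes sum to $O(k)$.

Several ingredients have earlier sources. Blocks made of an anchor and random offsets, and the same charging of thresholds, appear in the discrete algorithm of \cite{cl}. Trying all values of a few inner products with the frequency is the idea of Goldreich and Levin \cite{gl}. Location from phase differences follows \cite{hikp,ps,jls}. Lemma~\ref{lem:riesz} is an inequality of Ingham type (compare \cite{kmpv}), and our stopping rule is Lepski's \cite{lep}.

\section*{Roadmap}
Section~\ref{sec:pre} collects basic facts. Section~\ref{sec:hash} constructs the filter and the hashing. Section~\ref{sec:one} handles a single tone, and Section~\ref{sec:rec} proves the main theorem. Section~\ref{sec:lb} proves the lower bound, and Section~\ref{sec:end} lists open questions.

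\section{Preliminaries}\label{sec:pre}

\subsection{Notations}

By scaling and translating time, we assume that $T=1$ and that the window is $Q=[-\frac12,\frac12]^d$. This changes neither error. We write $\|h\|$ for $\|h\|_T$, $|z|$ for the Euclidean norm, and $[L]=\{0,\dots,L-1\}$. For a weight $w$, let $\langle h,h'\rangle_w=\int h\overline{h'}w$. All true frequencies have norm at most $R=\sqrt dF$, so comparing volumes gives
\begin{equation}\label{eq:Nk}
N/k\ge(\eta/4)^d .
\end{equation}
Arithmetic, elementary functions and random real numbers have unit cost.

Throughout, $\eps$ is a sufficiently small absolute constant and $\lambda=\eps^{1/20}$. The constants in $\lesssim$, $\eqsim$ and $O(\eps)$ are absolute and independent of $\eps$. We write $o(1)$ for a quantity bounded by a function of $\eps$ alone that tends to $0$ with $\eps$. Constants in sample and time bounds may depend on $\eps$.

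For a finite list $\M$ of tones, $x_\M$ is their sum. The true list is $\X$. A partial matching between two lists costs $\|p-q\|^2$ for each matched pair and $\|p\|^2$ for each unmatched tone. Let $D(\M,\M')^2$ be the least cost. Padding with zero tones shows that $D$ obeys the triangle inequality. A list of at most $k$ tones, padded to length $k$, has tone error at most $2D(\M,\X)^2$.

\subsection{Basic facts}

Let $\sinc(z)=\int_Qe_z=\prod_i\frac{\sin\pi z_i}{\pi z_i}$. Multiplying the corresponding one-dimensional inequalities gives
\begin{equation}\label{eq:sinc}
\sinc(z)^2\le(1+3|z|^2)^{-1},\qquad \sinc(z)\ge\max\{-\tfrac14,\,1-2|z|^2\}.
\end{equation}

\begin{fact}[Two tones, as in \cite{ps,jls}]\label{fact:two}
Let $t$ be uniform on $cQ$, where $\frac12\le c\le2$. Then
\[
\E|ve_f(t)-ue_\xi(t)|^2\eqsim|v-u|^2+(|v|^2+|u|^2)\min\{1,|f-\xi|^2\}.
\]
\end{fact}
\begin{proof}
With $S=\sinc(c(f-\xi))$, the left side is $\frac{1+S}2|v-u|^2+\frac{1-S}2|v+u|^2$. Apply \eqref{eq:sinc}.
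\end{proof}

In particular, tone error $O(\N^2)$ implies $|v_j-v_j'|\lesssim\N$. It also implies $|f_j-f_j'|\lesssim\N/(T|v_j|)$ whenever $|v_j|$ is a large enough multiple of $\N$.

\begin{fact}[Nets]\label{fact:net}
For $a\ge b>0$, at most $(11a/b)^d$ points of $(b/\sqrt d)\Z^d$ have norm at most $2a$. They form a $b$-net of the ball of radius $a$.
\end{fact}
\begin{proof}
Lattice cells have diameter $b$, and the unit ball has volume at most $(2\pi e/d)^{d/2}$.
\end{proof}

\begin{fact}[Medians]\label{fact:med}
Take an odd number $m\ge3$ of independent complex variables with mean $c$ and variance at most $s^2$. Let $u$ be the median, taken separately in the real and imaginary parts. Then $\E(|u-c|^2-32s^2)_+\lesssim2^{-m}s^2$.
\end{fact}
\begin{proof}
By Chebyshev's inequality and a union bound, each part of $u-c$ exceeds $ys$ in absolute value with probability at most $(2/y)^m$. Integrate over $y\ge4$.
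\end{proof}

\section{Filter and hashing in multiple dimensions}\label{sec:hash}

\subsection{Construction and properties of the filter}

Let $\rho=\min\{d+1,\lceil\log_2(2k)\rceil\}$, and fix an integer $1\le r\le\rho$. Put $\kappa=k^{1/r}$ if $r\le d$, and $\kappa=1$ if $r=d+1$. Until Section~\ref{sec:lb} we assume the duration requirement
\begin{equation}\label{eq:dur}
\eta_1:=\eta/(100\rho)\ \ge\ 24\,d\,r\kappa/\eps^2 .
\end{equation}
A set of frequencies is \emph{separated} if it has at most $2k$ points, at pairwise distance at least $\eta_1$.

\begin{definition}[Filter]
Let $\beta=\eps/d$, $L=\lceil2(2k/\eps)^{1/r}\rceil$ and $\alpha=\beta/(rL)$. The matrix $\Sigma\in\R^{d\times r}$ has independent entries, each a sum of two independent uniform variables on $[-\alpha/2,\alpha/2]$. Let $n$ be uniform on $[L]^r$. For a function $\omega$ on $[L]^r$ with $|\omega|\le1$, define
\[
H_\omega(z)=\E_n[\omega(n)e_z(\Sigma n)],\qquad \Psi(z)=\E_\Sigma|H_1(z)|^2 .
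\]
\end{definition}

If $\|n\|_\infty\le L$, then $\|\Sigma n\|_\infty\le\beta$ and $|\Sigma n|\le\eps$. Let $Q_j=(1+2j\beta)Q$, which has volume $1+O(\eps)$ for $|j|\le3$.

\begin{lemma}[Properties of the filter]\label{lem:filter}
For every fixed $\omega$ and all $z,\Delta\in\R^d$:
\begin{description}
\item[Property I:] $\E|H_\omega(z)|^2\le\Psi(z)\le1$.
\item[Property II:] If $\Xi$ is separated, then $\sum_{\xi\in\Xi:\,|z-\xi|\ge\eta_1/2}\Psi(z-\xi)\le2\eps$.
\item[Property III:] $\E|H_\omega(z+\Delta)-H_\omega(z)|^2\lesssim\eps^2|\Delta|^2\int_0^1\Psi(z+y\Delta)\dd y$.
\end{description}
\end{lemma}
\begin{proof}
For independent $n$ and $n'$,
\[
\E|H_\omega(z)|^2=\E_{n,n'}\Big[\omega(n)\overline{\omega(n')}\prod_{l=1}^r\sinc\big(\alpha(n_l-n_l')z\big)^2\Big].
\]
The product is nonnegative, which gives Property I. By \eqref{eq:sinc},
\[
\Psi(z)\le\Big(\frac1L\sum_{m\in\Z}\frac1{1+3\alpha^2m^2|z|^2}\Big)^r\le\Big(\frac1L+\frac{2r}{\beta|z|}\Big)^r\le\Big(\frac2L\Big)^r+\Big(\frac{4r}{\beta|z|}\Big)^r .
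\]
In Property II the first term contributes at most $\eps$. By \eqref{eq:dur} so does the second, once we show that $\sum(\eta_1/|z-\xi|)^r\le(6\kappa)^r$. If $r\le d$, this sum is at most $2k\cdot2^r\le(4\kappa)^r$. Let $r=d+1$. At most $(3\cdot2^i)^d$ points lie within $2^i\eta_1$ of $z$, so the sum is at most $\sum_{i\ge0}(3\cdot2^i)^d2^{-(i-1)r}\le6^r$.

The derivative of $H_\omega$ along $\Delta$ is $2\pi\ii\sum_lL(\Delta^\top\Sigma_l)H_{\omega_l}$, where $\Sigma_l$ is the $l$-th column and $\omega_l(n)=\omega(n)n_l/L$. Since $L|\Delta^\top\Sigma_l|\le\eps|\Delta|/r$ always holds, Property III follows from Property I.
\end{proof}

\subsection{Converting between tone error and signal error}

An \emph{atom} is a function $a=ve_f-ue_\xi$, together with the segment from $\xi$ to $f$. A single tone is an atom whose segment is a point. An atom is \emph{short} if $|f-\xi|\le1$, and \emph{long} otherwise. By Fact~\ref{fact:two}, $|v||f-\xi|\lesssim\|a\|$ for short atoms, and $|v|+|u|\eqsim\|a\|$ for long ones. A family of at most $2k$ atoms is \emph{spread} if its segments are at pairwise distance at least $\eta_1$.

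\begin{lemma}[Near orthogonality]\label{lem:riesz}
Let $\mathbf 1_{Q_{-2}}\le w\le(1+O(\eps))\mathbf 1_Q$.
\begin{description}
\item[Property I:] If $\Xi$ is separated, then $\|\sum_{\xi\in\Xi}c_\xi e_\xi\|_w^2=(1+O(\eps))\sum|c_\xi|^2$.
\item[Property II:] If $\{a_j\}$ is spread, then $\|\sum a_j\|_w^2\eqsim\sum\|a_j\|^2$.
\end{description}
\end{lemma}
\begin{proof}
Let $s=\Sigma(n-n')$, so that $\E e_z(s)=\Psi(z)$. Lemma~\ref{lem:filter} bounds the off-diagonal row sums of the Gram matrix. Hence, for scalar or vector coefficients,
\begin{equation}\label{eq:gram}
\E_s\Big|\sum_{\xi\in\Xi}c_\xi e_\xi(s)\Big|^2=(1\pm2\eps)\sum|c_\xi|^2 .
\end{equation}
Every $\Phi\ge0$ satisfies $\int_{Q_{-3}}\Phi(t+s)\dd t\le\int\Phi w\le(1+O(\eps))\int_{Q_1}\Phi(t+s)\dd t$. This gives Property I. For Property II it remains to estimate $\E|\sum a_j(t+s)|^2$, with $t$ uniform on $Q_{-3}$ or on $Q_1$.

Write $a_j=v_je_{f_j}-u_je_{\xi_j}$ and $\Delta_j=f_j-\xi_j$. Let $b_j=a_j(t)e_{\xi_j}(s)$ for short atoms, and $b_j=a_j(t+s)$ for long ones. Then
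\[
\sum_j\big(a_j(t+s)-b_j\big)=2\pi\ii\int_0^1s^\top\sum_{j\text{ short}}v_je_{f_j}(t)\,\Delta_j\,e_{\xi_j+y\Delta_j}(s)\dd y .
\]
By \eqref{eq:gram} and $|s|\le\eps$, this has second moment $\lesssim\eps^2\sum\|a_j\|^2$.

Next, $\E|b_j|^2\eqsim\|a_j\|^2$. For short atoms this is Fact~\ref{fact:two}, and for long atoms it holds because $|\E e_{\Delta_j}(t+s)|\le0.6$ by \eqref{eq:sinc}. Finally, as a function of $s$, each $b_j$ combines at most two exponentials with frequencies on its segment. Their coefficients have second moment $\lesssim\|a_j\|^2$. Lemma~\ref{lem:filter} and the AM--GM inequality give $\sum_{i\ne j}|\E b_i\overline{b_j}|\lesssim\eps\sum\|a_j\|^2$, which completes the proof.
\end{proof}

A \emph{model} is a list of at most $k$ tones whose frequencies are at pairwise distance at least $4\eta_1$.

\begin{corollary}\label{cor:metric}
Let $\M,\M'$ be models and $1\le b\le\eta_1$. Pairing the tones whose frequencies are within $b$ gives a matching of cost $\eqsim D(\M,\M')^2$. For $b=\eta_1$, the pairs and the unmatched tones form a spread family. Hence $\|x_\M-x_{\M'}\|_w\eqsim D(\M,\M')$.
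\end{corollary}
\begin{proof}
The triangle inequality shows that this is a matching and that the family is spread. To bound the cost, start from an optimal matching. Breaking its pairs at distance above $b$ loses a constant factor, by Fact~\ref{fact:two}. Adding the remaining pairs at distance at most $b$ loses a factor of at most $2$.
\end{proof}

\subsection{Subsampled hashing}

\begin{definition}[Block]
Given $\Sigma$, a \emph{block} of size $B$ at $t\in Q_{-1}$ consists of the points $t+\Sigma n_b$, where $n_1,\dots,n_B$ are independent and uniform on $[L]^r$. For a function $h$ on $Q$, let
\[
y_{\xi,\omega}[h](t)=\frac1B\sum_{b=1}^Bh(t+\Sigma n_b)\,e_{-\xi}(\Sigma n_b)\,\omega(n_b),
\]
and let $\bar y_{\xi,\omega}[h](t)$ be its expectation over the $n_b$. We omit $\omega$ when $\omega=1$.
\end{definition}

Note that $\bar y_{\xi,\omega}[e_f]=H_\omega(f-\xi)e_f$. The anchor $t$ will always be marginally uniform on $Q_{-1}$. For every fixed $\Sigma$, the density of a sample point then satisfies the hypothesis of Lemma~\ref{lem:riesz}. From now on, $w$ is this density averaged over $\Sigma$. Let $\widehat h$ be the Fourier transform of $h\mathbf 1_Q$. By independence of the $n_b$ and by Plancherel's theorem,
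\begin{equation}\label{eq:var}
\E|y_{\xi,\omega}[h]-\bar y_{\xi,\omega}[h]|^2\le\frac{2\|h\|^2}B,\qquad
\E|\bar y_{\xi,\omega}[h]|^2\le\Lambda_h(\xi):=2\int|\widehat h(z)|^2\Psi(z-\xi)\dd z .
\end{equation}
At most one point of a separated set $\Xi$ is closer than $\eta_1/2$ to $z$. So Lemma~\ref{lem:filter} gives
\begin{equation}\label{eq:bessel}
\sum_{\xi\in\Xi}\Lambda_h(\xi)\le4\|h\|^2 .
\end{equation}

We always take $h=x-x_\M$ for a known model $\M$. The following Taylor method, as in \cite{ad}, processes a block quickly. Let $K=10rL$, so that $K^r\le k\,\ell^{O(r)}$.

\begin{fact}[Running time of a block]\label{fact:fft}
Let $\theta_1,\dots,\theta_m\in\R^r$ and $q\ge1$. The matrix $(e^{2\pi\ii\theta_j^\top n})_{j\le m,\,n\in[L]^r}$, or its transpose, can be applied to a vector $c$ with entrywise error $2^{-q}\|c\|_1$ in time $(m+k)\,\ell^{O(r)}(q+1)^{O(r)}$.
\end{fact}
\begin{proof}
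Write $\theta_j=\theta_j'+\phi_j$, where $\theta_j'$ is a nearest point of $K^{-1}\Z^r$. Then $|2\pi\phi_j^\top n|\le\pi/10$. Expand $e^{2\pi\ii\phi_j^\top n}$ to degree $q$. Each of the at most $(q+1)^r$ monomials needs one FFT on $\Z_K^r$.
\end{proof}

With $\theta=\pm\Sigma^\top\xi$, this evaluates $x_\M$ on a block, and then $y_\xi[h]$ for a list of $\xi$. We choose $q$ so that every computed value has absolute error at most $\tau_*$, a parameter fixed in Section~\ref{sec:main}.

\begin{lemma}[Error of hashing]\label{lem:hash}
Let $h=\sum_ja_j+g_1$ with $\{a_j\}$ spread, and let $z_j$ be an endpoint of the segment of $a_j$. There are numbers $\varphi_j$ with
$\sum_j\varphi_j\lesssim\eps\sum_j\|a_j\|^2+\|g_1\|^2+k\tau_*^2$
such that, for every $j$ and every fixed $\omega$, the computed value satisfies
\[
\E\big|y_{z_j,\omega}[h](t)-\bar y_{z_j,\omega}[a_j](t)\big|^2\lesssim\varphi_j+\|h\|^2/B .
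\]
\end{lemma}
\begin{proof}
Abbreviate $\bar y=\bar y_{z_j,\omega}$. For $i\ne j$, let
\[
\Psi_{ij}=\Psi(f_i-z_j)+\Psi(\xi_i-z_j)+\int_0^1\Psi(\xi_i+y\Delta_i-z_j)\dd y .
\]
We claim that $\E_\Sigma\|\bar y[a_i]\|^2\lesssim\Psi_{ij}\|a_i\|^2$. For a long atom, apply Property I of Lemma~\ref{lem:filter} to each of its tones. For a short atom, apply Properties I and III to
\[
\bar y[a_i]=H_\omega(\xi_i-z_j)\,a_i+\big(H_\omega(f_i-z_j)-H_\omega(\xi_i-z_j)\big)v_ie_{f_i}.
\]
For fixed $\Sigma$, the functions $\bar y[a_i]$ are again spread atoms. Lemma~\ref{lem:riesz} therefore gives $\E|\sum_{i\ne j}\bar y[a_i](t)|^2\lesssim\sum_{i\ne j}\Psi_{ij}\|a_i\|^2$. By \eqref{eq:var}, we may take
$\varphi_j=\sum_{i\ne j}\Psi_{ij}\|a_i\|^2+\Lambda_{g_1}(z_j)+\tau_*^2$.
The bound on $\sum\varphi_j$ follows from \eqref{eq:bessel} and from $\sum_{j:j\ne i}\Psi_{ij}\le6\eps$.
\end{proof}

Let $\textsc{Energy}(h)$ be the mean of $|h|^2$ over one block of size $\lceil k/\eps\rceil$, with fresh $\Sigma$ and $t$.

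\begin{corollary}[Estimating the energy]\label{cor:energy}
Let $h=x_U+g_1$ with $U\subseteq\X$. Put $M=\sum_U|v_j|^2$ and $G=\|g_1\|^2+k\tau_*^2$. Then $\E|\textsc{Energy}(h)-M|\lesssim\sqrt\eps M+\sqrt{MG}+G$.
\end{corollary}
\begin{proof}
The mean of $|x_U|^2$ over the block equals $\sum_U\overline{v_je_{f_j}(t)}\,y_{f_j}[x_U](t)$. Lemma~\ref{lem:hash} for exact values, together with Cauchy--Schwarz, shows that its expected distance from $M$ is $\lesssim\sqrt\eps M$. The remainder of the computed $h$ has expected mean square $\lesssim G$ on the block. Apply Cauchy--Schwarz again.
\end{proof}

\section{Locate and refine one tone}\label{sec:one}

An \emph{oracle} for a tone $q=ve_f$ with noise $\mu$ answers a query $t$ by $Y(t)=q(t)+\zeta$. Here $\zeta$ depends on $t$ and on fresh randomness, and $\E|\zeta|^2\le\mu^2$ for $t$ uniform on $Q_{-1}$. Put $\nu=\mu/|v|$. The procedures of this section choose their queries independently of the oracle, so many oracles can share them.

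\subsection{Sampling time points}

Let $\sigma=2^{-i}$. Cut $Q_{-1}$ into $2^{id}$ equal subcubes, choose one at random, and draw $t,t'$ independently from it. Both points are uniform on $Q_{-1}$. Moreover $t-t'=\sigma z$, where $z$ is distributed as the difference of two independent uniform points of $Q_{-1}$. Its covariance is $\vartheta I_d$ with $\vartheta\eqsim1$.

Let $W=\sgn Y(t)\,\overline{\sgn Y(t')}$, where $\sgn y=y/|y|$ and $\sgn0=1$. Since $|\sgn(q+\zeta)-\sgn q|\le2|\zeta|/|q|$,
\begin{equation}\label{eq:W}
\E|W-e_f(\sigma z)|^2\le16\nu^2 .
\end{equation}
A \emph{regression step} replaces a guess $\xi$ by $\xi'=\xi+\bar X/\sigma$. Here $\bar X$ is the mean of $m\ge d$ independent copies of $X=z\,\mathrm{Im}(We_{-\xi}(\sigma z))/(2\pi\vartheta)$.

\begin{lemma}\label{lem:step}
Let $\Delta=\sigma(f-\xi)$ and $\Delta'=\sigma(f-\xi')$. Then $\E|\Delta'|^2\lesssim\nu^2+|\Delta|^4+\frac dm|\Delta|^2$. Also, with probability at least $1-e^{-y}$, we have $|\Delta'|\lesssim\nu+|\Delta|^2+\sqrt{(d+y)/m}$.
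\end{lemma}
\begin{proof}
We have $\Delta'=\Delta-\bar X$. By \eqref{eq:W} and $|\sin a-a|\le a^2$, the variable $\mathrm{Im}(We_{-\xi}(\sigma z))-2\pi\Delta^\top z$ has $L_2$-norm $\lesssim\nu+|\Delta|^2$. Cauchy--Schwarz in each direction gives $|\E X-\Delta|\lesssim\nu+|\Delta|^2$. Since $|z|^2\le d$, we also have $\E|X|^2\lesssim d(\nu^2+|\Delta|^2)$. This proves the first claim.

For a unit vector $\theta$ we have $|\theta^\top X|\lesssim|\theta^\top z|$, so $\theta^\top X$ is sub-Gaussian with an absolute constant. The sub-Gaussian tail bound for sums, applied on a $\frac12$-net of the sphere, proves the second claim.
\end{proof}

\subsection{\textsc{LocateTone}}

\begin{lemma}\label{lem:locate}
There is a procedure \textsc{LocateTone} that makes $O(\log N)$ queries and runs in time $\poly(\log N)$. If $|f|\le R$ and $\nu\le\lambda^3$, then with probability at least $1-\lambda$ it returns $\xi$ with $|f-\xi|\le\lambda$.
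\end{lemma}
\begin{proof}
Let $J=\lceil\log_2(R/\lambda)\rceil$, so that $dJ=O(\log N)$. Start from $\xi=0$ and $\sigma=2^{-J}$. We raise $\sigma$ to $1$ while maintaining $\sigma|f-\xi|\le\lambda$. Each step will fail with probability at most $\lambda/J$.

\emph{Case (i): $d\ge\log_2J$.} Make a regression step with $m=O(d)$ large enough. Lemma~\ref{lem:step} gives $|\Delta'|\lesssim\lambda^2$, so $|\Delta'|\le\lambda/2$ and we may double $\sigma$. The total is $O(dJ)$ queries.

\emph{Case (ii): $d<\log_2J$.} Let $b=\lceil(\log_2J)/d\rceil$ and $\sigma'=\min\{1,2^b\sigma\}$. Take a $(\lambda^2/\sigma')$-net of the ball of radius $\lambda/\sigma$ around $\xi$. By Fact~\ref{fact:net}, it has $J^{O(1)}$ points. Draw $O(\log J)$ pairs at scale $\sigma'$, and choose the net point $\xi'$ with the largest empirical mean of $\mathrm{Re}(We_{-\xi'}(\sigma'z))$.

By Hoeffding's inequality and \eqref{eq:W}, all these means are within $5\lambda^3$ of $\sinc((1-2\beta)\sigma'(f-\xi'))^2$. Comparing with the net point nearest to $f$ and using \eqref{eq:sinc}, we get $\sigma'|f-\xi'|\lesssim\lambda^{3/2}$. This preserves the invariant. The total is $O(\lceil J/b\rceil\log J)=O(dJ)$ queries.
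\end{proof}

\subsection{\textsc{RefineTone}}

Given a guess $p=ue_\xi$, the procedure \textsc{RefineTone} makes $O(d)$ queries, as follows. The small constants $c_0,c_1<1$ are independent of $\eps$.
\begin{enumerate}
\item Reject if the mean of $|Y-p|^2$ over $\lceil1/\eps\rceil$ uniform queries exceeds $c_1|u|^2$.
\item Starting from $\xi$, make $\lceil\log_2(1/\eps)\rceil$ regression steps with $\sigma=1$ and $m=O(d)$. After each step, project onto the ball of radius $c_0$ around $\xi$. Call the result $\xi'$.
\item Query one more uniform $t$, and let $p'=u'e_{\xi'}$ with $u'=Y(t)e_{-\xi'}(t)$.
\end{enumerate}

\begin{lemma}\label{lem:reftone}
Let $\mathsf A$ be the event that the guess is not rejected.
\begin{description}
\item[Property I:] If $|f-\xi|\le c_0$, then $\E[\|p'-q\|^2\mathbf 1_{\mathsf A}]\lesssim\eps\|p-q\|^2+\mu^2$ and $|v|^2\Pr[\neg\mathsf A]\lesssim\|p-q\|^2+\mu^2$.
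\item[Property II:] If $|f-\xi|>c_0$, then $\E[\|p'\|^2\mathbf 1_{\mathsf A}]\lesssim\eps\|p-q\|^2+\mu^2$.
\end{description}
\end{lemma}
\begin{proof}
Regard steps 2 and 3 as always performed, so that $p'$ is independent of $\mathsf A$.

Suppose $|f-\xi|\le c_0$. Projection does not increase the distance to $f$, and it keeps $|\Delta|\le2c_0$. For small $c_0$ and large $m/d$, Lemma~\ref{lem:step} shows that each step halves $\E|\Delta|^2$, up to a term $\lesssim\nu^2$. Therefore
\[
|v|^2\E|f-\xi'|^2\lesssim\eps|v|^2|f-\xi|^2+\mu^2,
\]
which is also true for $v=0$. Moreover $\E|u'-v|^2\lesssim|v|^2\E|f-\xi'|^2+\mu^2$. Fact~\ref{fact:two} gives the first bound. For the second, use $|v|\le|u|+\|p-q\|$ and Markov's inequality, which gives $|u|^2\Pr[\neg\mathsf A]\lesssim\|p-q\|^2+\mu^2$.

Suppose $|f-\xi|>c_0$. By Fact~\ref{fact:two}, $P:=\E|p(t)-q(t)|^2\ge c_2(|u|+|v|)^2$ for a constant $c_2>0$. Take $c_1=c_2/8$. By Chebyshev's inequality, the mean of $|p-q|^2$ in step 1 is at least $P/2$, except with probability $O(\eps)$. In that case, acceptance forces the mean of $|\zeta|^2$ to be at least $P/8$. So $\Pr[\mathsf A]\lesssim\min\{1,\eps+\mu^2/P\}$. Multiply this by $\E|u'|^2\lesssim P+\mu^2$.
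\end{proof}

\section{Sparse recovery}\label{sec:rec}

\subsection{\textsc{Merge}}

\begin{lemma}\label{lem:merge}
Given a list $\mathcal A$ of $m$ tones, a procedure \textsc{Merge} returns at most $k$ of them, with frequencies at pairwise distance at least $5\eta_1$, such that:
\begin{description}
\item[Property I:] Let $\cF\subseteq\mathcal A$ have at most $k$ tones, with frequencies at pairwise distance at least $\eta/2$. There is an injection from $\cF$ into the output that does not decrease magnitudes and fixes every member of $\cF$ in the output.
\item[Property II:] $D(\textsc{Merge}(\mathcal A),\X)\lesssim D(\mathcal A,\X)$.
\end{description}
For two models we can also compute $\widetilde D$ with $D\le\widetilde D\lesssim D$. Both procedures fail with probability at most $e^{-y}$ and take expected time $(k+m^2/k)\poly(d,\log m,y)$, with $m=2k$ for the second.
\end{lemma}
\begin{proof}
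We use locality-sensitive hashing \cite{diim}. For a radius $a$, hash $\xi$ to the cell containing $\Gamma\xi$ in a randomly shifted grid. If $d\le\rho$, take $\Gamma=I_d$ and side $2\sqrt d\,a$. Otherwise take a $\rho\times d$ standard Gaussian matrix and side $2\rho a$. Two points within distance $a$ collide with probability at least $1/2$. Two points farther apart than $4\rho a$ collide with probability at most $1/k$. With $O(y+\log m)$ tables, every pair within $a$ collides somewhere, except with probability $e^{-y}$.

For \textsc{Merge} take $a=5\eta_1$, so that $4\rho a=\eta/5$. Process the tones by decreasing magnitude. For each tone, scan the kept tones in its cells, and discard it as soon as one lies within $\eta/5$. Every unsuccessful comparison is a collision of a far pair, which gives the time bound. Return the $k$ largest kept tones, or all of them if there are fewer.

Map each member of $\cF$ to itself if it was kept, and otherwise to the tone that removed it. This map is injective because $2\eta/5<\eta/2$. If an image was lost in the final truncation, replace it by an unused output tone. This proves Property I.

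For Property II, take an optimal matching of $\mathcal A$ with $\X$, of cost $D_0^2$. Let $\cF$ consist of the tones of $\mathcal A$ matched at frequency distance at most $1$. By Fact~\ref{fact:two}, the tones of both lists outside these pairs have total energy $\lesssim D_0^2$. The injection sends discarded members of $\cF$ outside $\cF$, so they too have total energy $\lesssim D_0^2$. Hence the surviving pairs form a matching of cost $\lesssim D_0^2$.

For $\widetilde D$ take $a=1$, and compute the cost of the matching in Corollary~\ref{cor:metric} with $b=1$. Each tone has at most one partner within $4\rho\le\eta_1$, so the same time bound holds.
\end{proof}

\subsection{\textsc{RefineStage}}

Let $\M$ be empty or an output of \textsc{Merge}, and let $h=x-x_\M$. The procedure $\textsc{RefineStage}(\M)$ draws one $\Sigma$. For every $p=ue_\xi\in\M$ it runs \textsc{RefineTone} on the oracle $p(t)+y_\xi[h](t)$. Each query is answered by a fresh block of size $\lceil k/\eps\rceil$, shared by all tones. The output $\M'$ lists the tones $p'$ that were not rejected. It is a model, and the procedure takes $O(kd)$ samples.

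\begin{lemma}\label{lem:refine}
Let $E=D(\M,\X)^2$ and $\N_0^2=\|g\|^2+k\tau_*^2$. There is a random set $U\subseteq\X$ such that
\[
\E\sum_U|v_j|^2\lesssim E+\N_0^2,\qquad \E D(\M',\X\setminus U)^2\lesssim\eps E+\N_0^2 .
\]
\end{lemma}
\begin{proof}
Pair $\M$ with $\X$ at radius $\eta_1$. By Corollary~\ref{cor:metric}, $h=\sum a_j+g$, where the atoms are spread and $\sum\|a_j\|^2\eqsim E$. Consider a model tone $p=ue_\xi$ in the atom $a$. Given $\Sigma$, its oracle is an oracle for $q=H_1(f-\xi)ve_f$, where $ve_f$ is its partner. If it has no partner, set $v=0$ and $f=\xi$. By Lemma~\ref{lem:hash}, the noises of these oracles satisfy $\E\sum\mu^2\lesssim\eps E+\N_0^2$.

Since $|H_1(f-\xi)-1|\le\min\{2,2\pi\eps|f-\xi|\}$, we always have $\|p-q\|\lesssim\|a\|$. If $|f-\xi|\le c_0$, we also have $\|q-ve_f\|\lesssim\eps\|a\|$ and $\|q\|\ge|v|/2$.

Let $\X\setminus U$ consist of the true tones whose partner lies within $c_0$ and is not rejected. Match each of them with its refined partner, and leave the other tones of $\M'$ unmatched. Summing Lemma~\ref{lem:reftone} gives the second bound. For the first, a true tone with no partner within $c_0$ has $|v|\lesssim\|a\|$ by Fact~\ref{fact:two}. The other members of $U$ are covered by the bound on rejection.
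\end{proof}

\subsection{\textsc{SearchStage}}

Let $I=\lceil\log_2(2/\delta)\rceil$. The procedure $\textsc{SearchStage}(h,\widehat M,\tau)$ has a \emph{sparse mode} and a \emph{dense mode}.
\begin{enumerate}
\item If $\widehat M<\tau^2/2$, return the empty list. Otherwise use blocks of size
\[
B=\big\lceil\eps^{-1}\big(\widehat M/\tau^2+k/(I+1)\big)\big\rceil .
\]
\item Form a list $\cL$ of candidate frequencies.

In sparse mode, draw one $\Sigma$ and a uniform $\theta_0\in[0,1)^r$. Each \emph{bin} $\theta\in\theta_0+K^{-1}[K]^r$ answers a query $t$ by $\frac1B\sum_bh(t+\Sigma n_b)e^{-2\pi\ii\theta^\top n_b}$. Run \textsc{LocateTone} on all bins, with shared blocks. Let $\cL$ list the results, and put $\Upsilon=K^r$.

In dense mode, let $\cL$ be the $\lambda$-net of the ball of radius $R$ from Fact~\ref{fact:net}, and put $\Upsilon=(I+1)(N/k)^2$.
\item Take an odd number of groups between $\log_2\Upsilon+3$ and $\log_2\Upsilon+5$. Each group has $\lceil1/\eps\rceil$ blocks, and each block has its own $\Sigma$ and $t$. For $\xi\in\cL$, let $u_\xi$ be the median of the group means of $y_\xi[h](t)e_{-\xi}(t)$.
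\item Let $\cS=\textsc{Merge}(\{u_\xi e_\xi:|u_\xi|\ge\tau/2\})$. If $\sum_\cS|u_\xi|^2>4\widehat M$, replace $\cS$ by the empty list. Return $\cS$.
\end{enumerate}
In sparse mode, $\log\Upsilon=O(\log k+r\log2r)=O(\log N)$ by \eqref{eq:Nk} and \eqref{eq:dur}, so the procedure uses $O(\log N)$ blocks. In dense mode it uses $O(\log(N/k)+\log I)$ blocks, and $|\cL|\le(11/\lambda)^dN\le k(N/k)^2$.

Define $\Tail(\tau)=\sum_{j:|v_j|\le\tau}|v_j|^2$.

\begin{lemma}\label{lem:search}
Let $h,U,M,G$ be as in Corollary~\ref{cor:energy}, and let $\widehat M=\textsc{Energy}(h)$. In either mode,
\[
\E D(\cS,U)^2\lesssim o(1)M+\Tail(\tau)+\eps^{-1/2}G .
\]
\end{lemma}
\begin{proof}
Step 4 ensures that $D(\cS,U)^2\le M+4\widehat M\le5M+4|\widehat M-M|$. By Corollary~\ref{cor:energy}, this proves the lemma if $G\ge\sqrt\eps M$.

Assume $G<\sqrt\eps M$. Then $\E|\widehat M-M|=o(1)M$, so any event of probability $o(1)$ contributes only $o(1)M$. We may therefore assume $M/2\le\widehat M\le2M$. If step 1 returns, then $M<\tau^2$ and the error is $M\le\Tail(\tau)$. Otherwise, Lemma~\ref{lem:riesz} gives
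\[
\|h\|^2\lesssim M,\qquad\|h\|_w^2=(1+o(1))M,\qquad\|h\|^2/B\lesssim\eps\tau^2 .
\]

\emph{Candidates.} Let $U'$ consist of the tones of $U$ with $|v_j|>\tau$ that have a candidate $\xi_j\in\cL$ within $\lambda$ of $f_j$. We claim that
\begin{equation}\label{eq:found}
\E\sum_{U\setminus U'}|v_j|^2\le\Tail(\tau)+o(1)M .
\end{equation}
This is clear in dense mode. In sparse mode, let $\theta$ be the bin nearest to $\Sigma^\top f_j$ modulo $\Z^r$. The difference $\phi=\Sigma^\top f_j-\theta$ is uniform on $[-\frac1{2K},\frac1{2K}]^r$ and independent of $\Sigma$. This bin returns $y_{f_j,\omega}[h]$ with $\omega(n)=e^{2\pi\ii\phi^\top n}$. Given $\Sigma$ and $\theta_0$, it is thus an oracle for $H_\omega(0)v_je_{f_j}$, where $|H_\omega(0)|\ge1/2$. Call its noise $\mu_j$.

By Lemma~\ref{lem:hash}, the sum of $\E\mu_j^2$ over the tones of $U$ above $\tau$ is $\lesssim\sqrt\eps M$. Among these tones, those with $\mu_j>\lambda^3|v_j|/2$ therefore have expected energy $\lesssim\lambda^{-6}\sqrt\eps M=o(1)M$. Each of the others is located with probability at least $1-\lambda$, by Lemma~\ref{lem:locate}. This proves \eqref{eq:found}.

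\emph{Estimates.} Condition on $\cL$. A group mean has expectation $c_\xi=\langle h,e_\xi\rangle_w$. By \eqref{eq:var}, its variance is at most $s_\xi^2=\eps(\Lambda_h(\xi)+2\|h\|^2/B)$.

We claim that $\sum_\cL s_\xi^2\lesssim\eps\Upsilon M$. In sparse mode this holds term by term. In dense mode, at most $(11\eta_1/\lambda)^d\le(N/k)^2$ net points lie within $\eta_1$ of a given one. Greedy colouring, followed by cutting the classes into pieces of size at most $k$, splits $\cL$ into at most $2(N/k)^2$ separated sets. The claim follows from \eqref{eq:bessel} and $|\cL|/B\le\Upsilon$.

By Fact~\ref{fact:med} and Markov's inequality, the exact medians satisfy $\sum_\cL(|u_\xi-c_\xi|^2-32s_\xi^2)_+\le\sqrt\eps M$ with probability $1-o(1)$. Assume this event. Rounding moves a median by at most $2\tau_*$, and $k\tau_*^2\le G$. So \eqref{eq:bessel} gives, simultaneously for all separated $\Xi\subseteq\cL$,
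\begin{equation}\label{eq:est}
\sum_{\xi\in\Xi}|u_\xi-c_\xi|^2\le o(1)\,(M+|\Xi|\tau^2).
\end{equation}

\emph{The output removes its own energy.} Let $\cS$ be the merged list, and let $P=\sum_\cS|u_\xi|^2\ge|\cS|\tau^2/4$. Property I of Lemma~\ref{lem:riesz} implies the Bessel inequality $\sum_\cS|c_\xi|^2\le(1+o(1))M$. With \eqref{eq:est}, this yields $P\le(1+o(1))M$ and $\sum_\cS|u_\xi-c_\xi|^2=o(1)M$. So step 4 keeps $\cS$, and
\begin{equation}\label{eq:drop}
\|h-x_\cS\|_w^2=\|h\|_w^2-2\,\mathrm{Re}\sum_\cS\overline{u_\xi}c_\xi+\|x_\cS\|_w^2=M-P+o(1)M .
\end{equation}

\emph{The output has enough energy.} Let $h'=\sum_{U'}v_je_{\xi_j}+x_{U\setminus U'}$. By Lemma~\ref{lem:riesz}, $\|h-h'\|_w^2\lesssim\lambda^2M+G$, and the Gram matrix of the exponentials in $h'$ is within $O(\eps)$ of the identity. Hence $\sum_{U'}|c_{\xi_j}-v_j|^2=o(1)M$. Since $|U'|\tau^2\le M$, \eqref{eq:est} gives $\sum_{U'}|u_{\xi_j}-v_j|^2=o(1)M$.

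If $|u_{\xi_j}|<\tau/2$, then $|v_j|\le2|u_{\xi_j}-v_j|$, so such tones of $U'$ have total energy $o(1)M$. Apply Property I of Lemma~\ref{lem:merge} to the remaining tones $u_{\xi_j}e_{\xi_j}$. It gives $P\ge\sum_{U'}|v_j|^2-o(1)M$. By Corollary~\ref{cor:metric} and \eqref{eq:drop},
\[
D(\cS,U)^2\lesssim\|h-x_\cS\|_w^2+G\le\sum_{U\setminus U'}|v_j|^2+o(1)M .
\]
Together with \eqref{eq:found}, this completes the proof.
\end{proof}

\subsection{\textsc{Recover}: the main result}\label{sec:main}

Let $A$ be a large constant. The algorithm \textsc{Recover} sets $\tau_0^2=\textsc{Energy}(x)/k$, $\tau_i^2=2^{-i}\tau_0^2$, $\tau_*=\tau_I$ and $\M_0=\emptyset$. If $\tau_0=0$, it returns $\M_0$. Otherwise it does the following for $i=0,\dots,I$, and then returns $\M_{I+1}$.
\begin{enumerate}
\item Let $\M_i'=\textsc{RefineStage}(\M_i)$, $h_i=x-x_{\M_i'}$ and $\widehat M_i=\textsc{Energy}(h_i)$.
\item If $\sum_{j\le i}\widehat M_j/\tau_j^2>Ak$, return $\M_i$.
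\item Let $\M_{i+1}=\textsc{Merge}\big(\M_i'\cup\textsc{SearchStage}(h_i,\widehat M_i,\tau_i)\big)$.
\item If $\widetilde D(\M_{i+1},\M_i)^2>Ak\tau_i^2$, return $\M_i$.
\end{enumerate}
It also returns the current $\M_i$ if it exceeds the time bound below.

\begin{theorem}[Main result]\label{thm:main}
Let $\rho=\min\{d+1,\lceil\log_2(2k)\rceil\}$ and $1\le r\le\rho$. Let $\kappa=k^{1/r}$ if $r\le d$, and $\kappa=1$ if $r=d+1$. Suppose that
\[
T\ge C\,d\,\rho\,r\,\kappa/\eta .
\]
With probability at least $9/10$, the output of \textsc{Recover} has tone error and signal error at most $C\N^2$.
\begin{description}
\item[Sparse mode:] It takes $O(k\log N+kd\log(1/\delta))$ samples and $k\,\ell^{O(r)}\poly(\log N)$ time.
\item[Dense mode:] It takes $O(k\log(N/k)+kd\log(1/\delta))$ samples, and the time grows by a factor $(N/k)^{O(1)}$.
\end{description}
All constants are absolute.
\end{theorem}

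\begin{proof}
For large $C$, the hypothesis implies \eqref{eq:dur}. With probability at least $0.99$, no call to Lemma~\ref{lem:merge} fails. We analyse the run in which any failed call is replaced by a correct one.

\paragraph{Sample complexity.}
Step 1 takes $O(kd)$ samples in each of $I+1$ rounds. A search that takes any samples has $\widehat M_i/\tau_i^2\ge1/2$. So the test in step 2 ensures that the block sizes $B$ of all searches sum to $O(k)$. Multiplying by the number of blocks in a search gives both bounds.

\paragraph{One round.}
Ignore the stopping rules for now, and let $E_i=D(\M_i,\X)^2$. With $U$ from Lemma~\ref{lem:refine}, we have $h_i=x_U+g_1$, where $g_1=g+x_{\X\setminus U}-x_{\M_i'}$. Given $\M_i$, that lemma and Corollary~\ref{cor:metric} yield
\[
\E M\lesssim E_i+\N_0^2,\qquad \E G\lesssim\eps E_i+\N_0^2 .
\]
By Lemma~\ref{lem:merge}, $E_{i+1}\lesssim D(\M_i',\X\setminus U)^2+D(\cS,U)^2$. Lemma~\ref{lem:search} now shows that the conditional mean of $E_{i+1}$ is $\lesssim o(1)E_i+\Tail(\tau_i)+\eps^{-1/2}\N_0^2$. Fix $\eps$ small enough. Then, for an absolute constant $C_1$,
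\begin{equation}\label{eq:round}
\E E_{i+1}\le\tfrac14\E E_i+C_1\big(\Tail(\tau_i)+\N_0^2\big),\qquad \E\widehat M_i\le C_1(\E E_i+\N_0^2).
\end{equation}

\paragraph{All rounds.}
Let $V=\sum|v_j|^2$. The first call to \textsc{Energy} has no rounding error.

Suppose first that $\|g\|^2>\sqrt\eps V$. Then $k\tau_0^2=O(\|g\|^2)$ with probability at least $0.99$. By step 4, the output lies within distance $\sum_i\sqrt{Ak}\,\tau_i=O(\|g\|)$ of the empty list. So does $\X$, and the output is within $O(\N)$ of $\X$.

Now suppose that $\|g\|^2\le\sqrt\eps V$. By Corollary~\ref{cor:energy}, $V/2\le k\tau_0^2\le2V$ with probability at least $0.99$. Condition on such a $\tau_0$. Then $k\tau_I^2\le\delta V$, so $\N_0\le\N$. Let $i^*\le I$ be the least index with $k\tau_{i^*}^2\le\N^2$. Since $\N^2\le2V$, summing geometric series gives
\[
\sum_{i\le i^*}\frac{\N^2}{\tau_i^2}\le8k,\qquad
\sum_i\frac{\Tail(\tau_i)}{\tau_i^2}=\sum_{j=1}^k\ \sum_{i:\,\tau_i\ge|v_j|}\frac{|v_j|^2}{\tau_i^2}\le2k .
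\]
Also $E_0/\tau_0^2\le2k$. Divide the first inequality of \eqref{eq:round} by $\tau_{i+1}^2=\tau_i^2/2$ and sum over $i\le i^*$. With the second inequality, this gives
\[
\E\Big[\sum_{i\le i^*+1}E_i/\tau_i^2+\sum_{i\le i^*}\widehat M_i/\tau_i^2\Big]=O(k).
\]
With probability at least $0.99$, the bracket is $O(k)$. For large $A$, neither step 2 nor step 4 then stops a round $i\le i^*$, and $E_{i^*+1}=O(\N^2)$. Later rounds move the accepted model by at most $\sum_{i>i^*}\sqrt{Ak}\,\tau_i=O(\N)$.

In both cases, the output $\M$ satisfies $D(\M,\X)=O(\N)$, which bounds the tone error. By Corollary~\ref{cor:metric}, $\|x_\M-x\|\lesssim D(\M,\X)+\|g\|$, which bounds the signal error.

\paragraph{Running time.}
The time limit is harmless in the first case. We check that it is rarely reached in the second. Every sample point has density at most $2$, given the earlier rounds. So with probability at least $0.99$, all sampled values of $x$ are at most $\poly(k,\ell,\log N)\,\tau_0$. The same bound then holds for all model coefficients.

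Hence degree $q=O(\ell+\log\log N)$ suffices in Fact~\ref{fact:fft}. Since $r\le\ell$ and $y^r\le r^re^y$, we have $(q+1)^r\le\ell^{O(r)}\poly(\log N)$. There are $\poly(\ell,\log N)$ blocks. Lists have at most $k\,\ell^{O(r)}$ entries in sparse mode, and at most $k(N/k)^2$ in dense mode. Fact~\ref{fact:fft}, Lemmas~\ref{lem:locate} and~\ref{lem:merge}, and Markov's inequality give the stated time, except with a further probability $0.01$. The failure probabilities sum to less than $1/10$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $r=\min\{\rho,\,1+\lfloor c\gamma\log k/\log\ell\rfloor\}$ for a small constant $c$. Then $\kappa\le\ell^{1/(c\gamma)}$, and the factor $\ell^{O(r)}$ in the time is at most $k^{\gamma/2}\poly(\ell)$. Use dense mode if $N/k\le k^{c\gamma}$. Otherwise $\log N=O(\gamma^{-1}\log(N/k))$, and we use sparse mode.
\end{proof}

\begin{remark}[Non-adaptive sampling and high probability]\label{rem:var}
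The sample points depend on the signal only through the block sizes $B$. The analysis allows us to round these up to powers of two. They are at least $k/(I+1)$ and sum to $O(k)$, so only $O(\log I)$ values occur. For each value $B$, draw in advance the samples for $O(k/B)$ searches. This gives a non-adaptive algorithm with at most $O(\log\log(4/\delta))$ times as many samples.

For failure probability $e^{-y}$, make $O(y)$ independent runs, and return an output whose median distance $\widetilde D$ to the outputs is smallest. If most runs succeed, the triangle inequality places it within $O(\N)$ of $\X$.
\end{remark}

\section{Lower bound}\label{sec:lb}

We count frequency sets, as is usual in sparse recovery (compare \cite{hikp}). The noise is used to round the signal to a bounded alphabet, so that adaptivity cannot help.

\begin{theorem}[Formal version of Theorem~\ref{thm:introlb}]\label{thm:lb}
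Let $\mathcal C\ge1$, $\delta\le1/(10\mathcal C^2)$ and $\eta T\ge1600$. Suppose that $2k\vol(\mathsf B_\eta)\le(2F)^d$, where $\mathsf B_\eta$ is a ball of radius $\eta$. Consider a randomized adaptive algorithm that takes at most $m$ samples and, on every instance, has tone error at most $\mathcal C^2\N^2$ with probability at least $2/3$. Then
\[
m=\Omega\big(k\log(N/k)/\log(2\mathcal C)\big).
\]
\end{theorem}
\begin{proof}
Let $T=1$. Draw each $f_j$ uniformly from the points of $[-F,F]^d$ at distance at least $\eta$ from the earlier ones. Its conditional density is at most $2/(2F)^d$. Let the $v_j$ be independent random signs, so that $\E|x^*(t)|^4\le3k^2$.

Put $a=1/(20\mathcal C)$. Where $|x^*(t)|\le\sqrt k/a$, let $x(t)$ be a nearest point of $a\sqrt k\,(\Z+\ii\Z)$. Elsewhere let $x(t)=0$. Then $x$ takes values in a fixed set of size $Z=O(\mathcal C^4)$, and $\E\|g\|^2\le a^2k/2+3a^2k$. With probability at least $0.9$ we have $\|g\|^2\le40a^2k$, and hence $\mathcal C^2\N^2\le k/5$.

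By \eqref{eq:sinc}, a true tone with no output frequency within distance $1$ contributes at least $3/4$ to the tone error. So with probability above $1/2$, at least $k/2$ true frequencies lie within distance $1$ of output frequencies. Fix the coins of the algorithm so that this remains true. There are now at most $Z^m$ possible outputs.

For a fixed output, each $f_j$ lies that close with conditional probability at most $2k\vol(\mathsf B_1)/(2F)^d\le5^dk/N$. A union bound and \eqref{eq:Nk} give
\[
\tfrac12\le Z^m\cdot2^k\,(5^dk/N)^{k/2}\le Z^m(k/N)^{k/4}.\qedhere
\]
\end{proof}

Under the duration requirement of Theorem~\ref{thm:main}, the same bound holds for the signal error, with any output function and a smaller constant in the condition on $\delta$. Indeed, we can replace the output by a nearly closest sum of $k$ admissible tones and apply Corollary~\ref{cor:metric}.

\section{Conclusion and future directions}\label{sec:end}

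At constant precision, the robust continuous sparse Fourier transform has sample complexity $\Theta(k\log(N/k))$ in every dimension. This is attained in almost linear time, with an approximation ratio independent of $d$. We leave three questions open.

\paragraph{Precision.} The term $kd\log(1/\delta)$ arises because every round refines the known tones with fresh samples. Removing it seems to require reusing them.

\paragraph{Running time.} At duration $\poly(d,\ell)/\eta$, we do not know whether $k^{1+\gamma}$ can be replaced by $k$. We have also not tried to optimize the duration.

\paragraph{Approximation ratio.} Our constant is large. The stronger question of \cite{jls}, whether the signal error can be brought arbitrarily close to $\N^2$, is not settled here.

\end{document}
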